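\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title{A Manin--Mumford theorem for moduli of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\bbC{\mathbb{C}}
\newcommand\scrO{\mathscr{O}}
\newcommand\scrL{\mathscr{L}}
\newcommand\scrM{\mathscr{M}}
\newcommand\scrN{\mathscr{N}}
\newcommand\scrR{\mathscr{R}}
\newcommand\tr{\operatorname{tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\diag{\operatorname{diag}}
\newcommand\dist{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}

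\begin{abstract}
We show that a closed affine subvariety of the de Rham moduli space of a
smooth complex projective variety contains only finitely many connections
of geometric origin, and indeed only finitely many which underlie a complex
variation of Hodge structure. For logarithmic connections on a curve with
fixed poles and exponents, we use the $p$-curvature to obtain the same
finiteness in every one-parameter family with nonconstant monodromy
character, and among the Fuchsian equations of any order with a given
Riemann scheme.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth complex projective variety. Monodromy identifies the
moduli space $M_{dR}$ of rank $r$ integrable connections on $Y$ with the
affine variety $M_B$ of characters of $\pi_1(Y)$. The identification is
holomorphic but not algebraic \cite{Sim94}, and one would like to know how
the connections of geometric origin are distributed for the algebraic
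structure of $M_{dR}$. When $r=1$ they are the torsion points of an
algebraic group. The Manin--Mumford theorem of Raynaud \cite{Ray83}, as
extended by Hindry \cite{Hin88}, then implies that a closed affine
subvariety, for example a curve, contains only finitely many of them. For
products of elliptic curves, Jones and Schmidt \cite{JS21} proved a version
in which all unitary connections take the place of the torsion points.

In higher rank there is no group law. The finiteness theorems of Deligne
\cite{Del87} and Litt \cite{Lit21} restrict the coefficients of the
monodromy, and do not see algebraic subvarieties of $M_{dR}$. The classical
test case is the accessory parameter problem \cite{Beu02}: among the
Fuchsian equations with given singular points and exponents, which come from
geometry? For second order equations with four singular points on the
sphere, Eremenko \cite{Ere20} used the asymptotics of traces to prove that
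only finitely many have unitary monodromy, and he raised the question for
more singular points. Related discreteness theorems for projective
structures on closed surfaces are due to Faltings \cite{Fal83} and Baba
\cite{Bab23}.

Characteristic $p$ suggests an answer. There a connection has a Higgs field
attached to it algebraically, namely its $p$-curvature; this is the basis of
the nonabelian Hodge theory of Ogus and Vologodsky \cite{OV07} and of its
logarithmic extension by Schepler \cite{Sch08}. Connections of geometric
origin have nilpotent $p$-curvature for almost all $p$ \cite{Kat70}. On a
curve the nilpotent locus in $M_{dR}$ is proper \cite{Gro16}, so it meets a
closed affine subvariety in a finite set. However, this set grows with $p$,
and the excluded primes depend on the connection, so no finiteness in
characteristic zero follows directly.

Our aim is to prove this finiteness in every rank. We work with the larger
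class of connections \emph{of Hodge type}, those whose semisimplified
monodromy underlies a polarizable complex variation of Hodge structure. The
main results are the following.
\begin{enumerate}
\item A closed affine subvariety of $M_{dR}$ contains only finitely many
  points of Hodge type, and for curves their number is bounded in terms of
  the degree. These points are never Zariski dense in a closed irreducible
  subvariety $Z$ of positive dimension which carries $\dim Z$ algebraically
  independent regular functions (Corollary \ref{cor:mm}).
\item In a one-parameter algebraic family of logarithmic connections on a
  curve, with fixed poles and exponents, either the monodromy character is
  constant or only finitely many members are of Hodge type (Theorem
  \ref{thm:curves}).
\item On any curve and in any order, only finitely many Fuchsian equations
  with given singular points and exponents are of Hodge type (Theorem
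  \ref{thm:fuchs}). In order two this answers Eremenko's question
  (Corollary \ref{cor:sph}).
\end{enumerate}

We sketch the method. A character of Hodge type is fixed by the
antiholomorphic involution $\chi\mapsto\chi^*$ which takes the conjugate of
the dual, and such characters lie in a compact set. Given a family $Z$, we
complexify the fixed locus to the analytic set
\begin{equation}\label{eq:W}
W=\{(z,z')\in Z\times Z^c:\chi(z')=\chi(z)^*\},
\end{equation}
where $Z^c$ is $Z$ with the conjugate complex structure. As $z$ tends to
infinity, the rescaled connection tends to a Higgs field. We show that its
eigenvalues depend only on the monodromy characters, so that on $W$ the
Higgs fields of $z$ and $z'$ have asymptotically opposite eigenvalues. This
produces a plurisubharmonic function on $W$ tending to $-\infty$, and the
maximum principle finishes the proof.

Section \ref{sec:exp} proves the statement about eigenvalues. It is an
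elementary form of the uniqueness of harmonic maps to buildings, and is
modelled on the treatment of the WKB approximation in \cite{KNPS15}. Section
\ref{sec:log} proves (ii) and (iii). There the logarithmic $p$-curvature
controls the poles of the limiting Higgs field; this is our only use of
characteristic $p$. Section \ref{sec:mm} proves (i) using Quillen metrics.
The function we use there is suggested by the holomorphic torsion of Cappell
and Miller \cite{CM10} and by the complex Chern--Simons bundle \cite{EFW21};
the new point is its decay at infinity.

These results fall short of a full analogue of Raynaud's theorem, which
would say that a subvariety of $M_{dR}$ with a dense set of points of
geometric origin is also algebraic in $M_B$. That statement is false for
points of Hodge type, already in rank one, so its proof would need
arithmetic input.

\section{Exponents of a Sequence of Local Systems}\label{sec:exp}

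Let $X$ be a smooth connected projective curve over $\bbC$, let $S\subset X$
be finite, and let $M_B$ be the affine variety of characters of
$r$-dimensional representations of $\pi_1(X\setminus S)$. We write $V^*$ for
the complex conjugate of the dual of a local system $V$, so that
$\chi^*(\gamma)=\overline{\chi(\gamma^{-1})}$.

Unitary local systems are of Hodge type. So are those of geometric origin,
meaning that each irreducible constituent occurs, over a dense open set, in
the cohomology of a smooth projective family; see \cite[1.13]{Del87} and
\cite[4.11]{Sch73}. We shall use two known facts.
\begin{itemize}
\item[(a)] The characters of Hodge type satisfy $\chi=\chi^*$, and they lie
  in a compact subset of $M_B$ \cite[\S1]{Del87}.
\item[(b)] Every compact subset of a good quotient of a complex variety by a
  reductive group is the image of a compact set of points with closed orbits
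  \cite{Nee85}.
\end{itemize}

\subsection{Adapted Bases}

Fix a nonempty finite set $\Sigma\supseteq S$, put $U=X\setminus\Sigma$, and
fix real numbers $R_n\to\infty$. All limits are taken along a fixed
nonprincipal ultrafilter, so a choice among finitely many alternatives may
be assumed independent of $n$. We write $a_n\lesssim b_n$ if
$a_n\le e^{o(R_n)}b_n$, uniformly in any other variables, and
$a_n\approx b_n$ if also $b_n\lesssim a_n$.

\begin{definition}
Let $V_n$ be local systems of rank $r$ on $U$ with hermitian norms. Let
$\Delta\Subset U$ be a coordinate disc with center $x_0$, let
$\theta_1,\dots,\theta_r$ be holomorphic one-forms near $\overline\Delta$,
and put $\phi_i(x)=\re\int_{x_0}^x\theta_i$. Flat bases $(e_{n,i})_i$ of
$V_n|_\Delta$ are \emph{adapted}, with \emph{exponents} $\theta_i$, if
\[ \Big\|\sum_i c_ie_{n,i}\Big\|_x\approx\max_i|c_i|e^{R_n\phi_i(x)}
   \qquad(x\in\Delta,\ c\in\bbC^r). \]
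The sequence $V_n$ is \emph{moderate} if there are $C$ and $0<\kappa\le1$
such that $U$ is covered by discs with adapted bases whose exponents satisfy
$|\theta_i|\le C\dist(\cdot,\Sigma)^{\kappa-1}$, for a fixed metric on $X$.
\end{definition}

After rescaling, adapted bases restrict to smaller discs. Sums, tensor
products, duals and exterior powers of moderate sequences are moderate, with
the evident exponents. In particular the exponents of $V_n^*$ are the
$-\theta_i$.

\begin{example}\label{ex:bounded}
A bounded sequence in $M_B$ comes from a moderate sequence with exponents
zero. Indeed, by (b) it comes from a bounded sequence of representations,
and we glue constant local norms with a fixed partition of unity.
\end{example}

\begin{lemma}\label{lem:line}
Let $V_n$ be moderate and let $L_n\subseteq V_n$ be local subsystems of rank
one. On a disc $\Delta$ with adapted bases, let $w_n=\sum w_{n,i}e_{n,i}$
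generate $L_n$, and suppose that $|w_{n,j}|\approx\max_i|w_{n,i}|$. Then
\[ |w_{n,i}|e^{R_n\phi_i}\lesssim|w_{n,j}|e^{R_n\phi_j} \]
on $\Delta$ for every $i$. If the $L_n$ are trivial, then $\theta_j=0$.
\end{lemma}

\begin{proof}
Normalize so that $\max_i|w_{n,i}|=1$, and let
$a_i=\lim R_n^{-1}\log|w_{n,i}|\in[-\infty,0]$. Then
$R_n^{-1}\log\|w_n\|$ tends uniformly to the subharmonic function
$u=\max_i(a_i+\phi_i)$. On overlapping discs these functions differ by
locally constant ones. Hence $du$ is a global form on $U$, of size
$O(\dist(\cdot,\Sigma)^{\kappa-1})$, and $dd^cu$ is a global positive
measure.

Let $\eta_\epsilon$ be a cutoff function which vanishes within distance
$\epsilon$ of $\Sigma$, equals $1$ beyond $2\epsilon$, and has gradient
$O(1/\epsilon)$. Then
\[ \int\eta_\epsilon\,dd^cu=-\int d\eta_\epsilon\wedge d^cu
   =O(\epsilon^\kappa), \]
so $u$ is harmonic. The function $u-\phi_j$ is harmonic, nonnegative, and
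zero at $x_0$. It therefore vanishes, which is the first assertion.

If the $L_n$ are trivial, global generators make $u$ a single-valued
harmonic function on $U$. The bound on $du$ shows that $u$ is bounded, hence
constant.
\end{proof}

For hermitian forms $h_0,h_1$ on a vector space, let
$h_\tau=h_0(h_0^{-1}h_1)^\tau$ be the geodesic joining them. Recall that the
midpoint $h_{1/2}$ is monotone in $h_0$ and in $h_1$.

\begin{proposition}\label{prop:unique}
Let $V_n$ and $V_n'$ be moderate, with adapted bases on $\Delta$.
\begin{enumerate}
\item If $V_n=V_n'$ as local systems, then their exponents on $\Delta$ agree
  up to order, and the midpoints of the two norms have adapted bases on
  $\Delta$ with the same exponents.
\item If $V_n$ and $V_n'$ have the same character, then their exponents on
  $\Delta$ agree up to order.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $g=g_n$ be the matrix taking coordinates in the first basis to
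coordinates in the second. After reordering both bases, Gaussian elimination
with complete pivoting gives $g=B\diag(d_i)T$. Here $B$ and $T$ are lower
and upper unitriangular with entries bounded by $1$, and
$|d_{i+1}|\le2|d_i|$. Thus the leading $k\times k$ minor of $g$ is the
largest one, up to a factor depending only on $r$.

The minors $\det g_{I,J}$ are the coordinates of the global section
$\mathrm{id}$ of $\wedge^kV_n^\vee\otimes\wedge^kV_n'$, with exponents
$\sum_I\theta_i'-\sum_J\theta_j$. The last assertion of Lemma \ref{lem:line}
gives $\sum_{i\le k}\theta_i'=\sum_{i\le k}\theta_i$ for all $k$, so
$\theta_i'=\theta_i$.

Each entry $B_{ik}$ or $T_{kj}$ is the quotient of a $k\times k$ minor by
the leading one. The first assertion of the lemma therefore gives
\[ |B_{ik}|e^{R_n(\phi_i-\phi_k)}\lesssim1,\qquad
   |T_{kj}|e^{R_n(\phi_k-\phi_j)}\lesssim1. \]
So $B$, $T$ and their inverses preserve the norm $\max|c_i|e^{R_n\phi_i}$ up
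to $\approx$. In the coordinates $y=Tc$ our two norms are
$\approx\max|y_i|e^{R_n\phi_i}$ and $\approx\max|d_iy_i|e^{R_n\phi_i}$. By
monotonicity their midpoint is
$\approx\max|d_i|^{1/2}|y_i|e^{R_n\phi_i}$. This proves (i).

For (ii), let $L_n\subseteq V_n$ be local subsystems of rank $k$. On a disc
with adapted bases, let $J$ index a largest Pl\"ucker coordinate of $L_n$.
Then $L_n$ has a basis $\ell_j=e_j+\sum_{i\notin J}c_{ij}e_i$, $j\in J$,
where the $c_{ij}$ are ratios of Pl\"ucker coordinates. Lemma
\ref{lem:line}, applied to $\wedge^kL_n$, gives
$|c_{ij}|e^{R_n\phi_i}\lesssim e^{R_n\phi_j}$. Hence the $\ell_j$ together
with the $e_i$, $i\notin J$, again form adapted bases.

It follows that $L_n\oplus V_n/L_n$, with the induced norms, is moderate
with the same exponents as $V_n$. Repeating this, we may replace $V_n$ and
$V_n'$ by their semisimplifications, to which (i) applies.
\end{proof}

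\subsection{The WKB Approximation}

The next lemma is classical in substance; compare \cite{KNPS15}. We include
a proof because multiple eigenvalues must be allowed.

\begin{lemma}\label{lem:wkb}
Let $\theta$ be a matrix of rational one-forms on $X$. Let $A_n$ be matrices
of holomorphic one-forms, defined on open sets which exhaust $U$, such that
$A_n/R_n\to\theta$ locally uniformly. After enlarging $\Sigma$, the
solutions of $ds=A_ns$ with the Euclidean norm have adapted bases near every
point of $U$, whose exponents are the eigenvalues of $\theta$.
\end{lemma}

\begin{proof}
Enlarge $\Sigma$ so that $\theta$ is locally holomorphically
triangularizable, and so that two eigenvalues which agree at a point agree
near it. Work near a point $x=0$. Triangularize $\theta$, and conjugate by
constant diagonal matrices which degenerate sufficiently slowly. This
changes the norm only up to $\approx$, and the system becomes
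\[ s'=R_n(\Lambda+\Xi_n)s,\qquad\epsilon_n=\sup\|\Xi_n\|\to0, \]
with $\Lambda$ diagonal. Group the coordinates in blocks according to the
distinct entries $\lambda_1,\dots,\lambda_m$ of $\Lambda$. After rotating
$x$ and reordering, $\re\lambda_1(0)>\dots>\re\lambda_m(0)$.

Choose $c>0$ and a small thin rhombus $Q$ with long diagonal $[-\rho,\rho]$
such that $\re(v(\lambda_k-\lambda_{k+1}))\ge c$ on $Q$ whenever $v$ is the
unit direction of a segment from $-\rho$ to $Q$, or from $Q$ to $\rho$.
Write a solution as $(s^+,s^-)$, where $s^+$ consists of the first $k$
blocks. Along a segment starting at $-\rho$, the ratio $q=\|s^-\|/\|s^+\|$
satisfies
\[ \dot q\le R_n(-cq+4\epsilon_n) \]
as long as $q\le1$. Hence a solution which lies in the first $k$ blocks at
$-\rho$ stays within an angle $O(\epsilon_n)$ of them throughout $Q$. In the
same way, a solution which lies in blocks $k,\dots,m$ at $\rho$ stays within
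an angle $O(\epsilon_n)$ of those.

The solutions satisfying both conditions form a space $H_k$ whose dimension
is at least the size of the $k$th block, and they stay within an angle
$O(\epsilon_n)$ of that block. So the $H_k$ decompose the solution space,
and are almost orthogonal at every point of $Q$. For $s\in H_k$ we have
$\|s'-R_n\lambda_ks\|=O(\epsilon_nR_n)\|s\|$, whence
$\|s(x)\|\approx\|s(0)\|\exp(R_n\re\int_0^x\lambda_k)$. Bases of the $H_k$
which are orthonormal at $0$ are therefore adapted.
\end{proof}

\section{Logarithmic Families}\label{sec:log}

Put $\Omega=\Omega^1_X(S)$. By a \emph{family} over an irreducible variety
$Z^\circ$ we mean a rank $r$ vector bundle $\scrM$ on $X\times Z^\circ$ with
a relative connection $\nabla:\scrM\to\scrM\otimes\Omega$, such that the
characteristic polynomial of the residue at each point of $S$ is constant on
$Z^\circ$. We write $\chi:Z^\circ\to M_B$ for the monodromy.

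\subsection{Completions and $p$-curvature}

\begin{definition}\label{def:completion}
A \emph{completion} of the family consists of a projective compactification
$\bar Z$ of $Z^\circ$ and an effective Cartier divisor $D$, disjoint from
$Z^\circ$, with the following property. Let $z_0\in\bar Z$, and let $t$ be a
local equation of $D$ at $z_0$. Then $\scrM$ has a basis over
$\bbC(X\times\bar Z)$ in which $\nabla=d-A$, where $tA$ is regular at the
generic point of $X\times\{z_0\}$. Moreover, if $z_0\in D$, the restriction
$\theta$ of $tA$ to $X\times\{z_0\}$ is not nilpotent.
\end{definition}

Fix a completion and put $Z=\bar Z\setminus D$. Given $z_0$, choose $\Sigma$
so that $tA$ is regular along $U\times\{z_0\}$. For $z\in Z$ near $z_0$, the
matrix $A(\cdot,z)$ is holomorphic on any prescribed compact deformation
retract of $U$. Its monodromy character depends holomorphically on $z$, and
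equals $\chi(z)$ for general $z$. Thus $\chi$ extends holomorphically to
$Z$, and it is computed by $A(\cdot,z)$ for all $z\in Z$ near $z_0$.

\begin{lemma}\label{lem:pcurv}
For $z_0\in D$, the $j$th coefficient $c_j(\theta)$ of the characteristic
polynomial of $\theta$ lies in $B_j=H^0(X,\Omega^{\otimes j}(-S))$.
\end{lemma}

\begin{proof}
Spread out all the data over a finitely generated ring, and reduce at a
sufficiently general closed point, of characteristic $p$. The orders of the
zeros and poles of $c_j(\theta)$ are unchanged, so we may work over an
algebraically closed field $k$ of characteristic $p$.

The logarithmic $p$-curvature $\psi$ is a linear map
$\scrM\to\scrM\otimes\Omega^{\otimes p}$ \cite[Appendix]{Sch08}. Hence
\[ t^{pj}c_j(\psi)=\sum_\nu g_\nu\beta_\nu, \]
where the $\beta_\nu$ form a basis of $H^0(X,\Omega^{\otimes pj})$ and
$g_\nu\in k(\bar Z)$. Let $x$ be a generically \'etale coordinate and
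$\partial=d/dx$. Since $\partial^p=0$ and $\partial t=0$, we have
$t^p\psi_\partial=(t\partial-tA_\partial)^p$. This matrix is regular at the
generic point of $X\times\{z_0\}$, where it restricts to
$(-\theta_\partial)^p$. Evaluating at enough general points of $X$, we find
that the $g_\nu$ are regular at $z_0$, and that
\[ \pm c_j(\theta)^p=\sum_\nu g_\nu(z_0)\beta_\nu. \]
So $c_j(\theta)$ is a regular section of $\Omega^{\otimes j}$.

At a point of $S$ with residue $\rho$, the value of $\psi$ is $\rho^p-\rho$,
whose characteristic polynomial is constant on $Z^\circ$. The value of
$\sum g_\nu\beta_\nu$ at that point is thus a constant multiple of $t^{pj}$,
and vanishes at $z_0$.
\end{proof}

In particular the eigenvalues of $\theta$ are
$O(\dist(\cdot,S)^{1/r-1})$ near $S$ and bounded elsewhere. Together with
Lemma \ref{lem:wkb}, this gives:

\begin{corollary}\label{cor:exponents}
Let $z_n\in Z$ tend to $z_0\in\bar Z$, and suppose that
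$\omega=\lim1/(R_nt(z_n))$ is finite. Then for suitable $\Sigma$ there is a
moderate sequence with characters $\chi(z_n)$ whose exponents are the
eigenvalues of $\omega\theta$. \qed
\end{corollary}

Note that $\omega=0$ if $z_0\notin D$. Taking $R_n=|t(z_n)|^{-1}$ and using
Proposition \ref{prop:unique}, we also see that for $z_0\in D$ the
$c_j(\theta)$ do not depend on the chosen basis.

\subsection{Families with Ample Boundary}

\begin{theorem}\label{thm:ample}
Suppose that $D$ is ample. Then $\chi:Z\to M_B$ is proper, the set $W$ of
\eqref{eq:W} is discrete, and only finitely many points of $Z$ are of Hodge
type.
\end{theorem}

\begin{proof}
Suppose that $z_n\to z_0\in D$ with $\chi(z_n)$ bounded, and take
$R_n=|t(z_n)|^{-1}$. By Corollary \ref{cor:exponents}, Example
\ref{ex:bounded} and Proposition \ref{prop:unique}, $\theta$ is nilpotent.
This contradiction shows that $\chi$ is proper.

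Choose linear coordinates $y_\alpha$ on the spaces $B_j$, with $y_\alpha$
defined on $B_{j(\alpha)}$. For a multiple $N$ of $2\cdot r!$, put
\[ b_\alpha(\theta)=y_\alpha\big(c_{j(\alpha)}(\theta)\big)^{N/j(\alpha)}. \]
These functions are homogeneous of degree $N$ in $\theta$, and they vanish
simultaneously only for nilpotent $\theta$. They depend regularly on
$z_0\in D_{red}$, since $y_\alpha$ is a linear combination of evaluations at
general points of $X$. So the $t^{-N}b_\alpha(\theta)$ glue to sections of
$\scrO(ND)$ on $D_{red}$. For $N$ large these extend, by Serre vanishing, to
sections on $\bar Z$. We regard the extensions as regular functions
$f_\alpha$ on $Z$, and define a pluriharmonic function on $Z\times Z^c$ by
\[ \Phi(z,z')=\re\sum_\alpha f_\alpha(z)\overline{f_\alpha(z')}. \]

We claim that $\Phi\to+\infty$ on $W$. Let $(z_n,z_n')\in W$ tend to
$(z_0,z_0')\notin Z\times Z$, and use primes for the data at $z_0'$. Put
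$R_n=\max(|t(z_n)|^{-1},|t'(z_n')|^{-1})$. Then at least one of
$\omega\theta$ and $\omega'\theta'$ is not nilpotent. Since
$\chi(z_n')=\chi(z_n)^*$, Proposition \ref{prop:unique} shows that
$\omega'\theta'$ and $-\omega\theta$ have the same eigenvalues. As $N$ is
even,
\[ \lim R_n^{-N}f_\alpha(z_n)=b_\alpha(\omega\theta)
   =b_\alpha(\omega'\theta')=\lim R_n^{-N}f_\alpha(z_n'). \]
Thus $R_n^{-2N}\Phi(z_n,z_n')$ tends to
$\sum|b_\alpha(\omega\theta)|^2>0$, proving the claim.

It follows that $\Phi$ attains a minimum on each irreducible component of
the closed analytic set $W$. It is then constant on that component, which is
therefore compact. Since $Z$ is affine, the component is a point. Finally,
by (a) the points $z$ of Hodge type lie in a compact subset of $Z$ and
satisfy $(z,z)\in W$.
\end{proof}

\subsection{Curves and Accessory Parameters}

Both applications rest on the following observation. Given an equation
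\begin{equation}\label{eq:ode}
y^{(r)}+a_1y^{(r-1)}+\dots+a_ry=0
\end{equation}
and a function $t$ of the parameters, the vector
$(y,ty',\dots,t^{r-1}y^{(r-1)})$ satisfies a system for which $tA_\partial$
is the companion matrix with coefficients $t^ja_j$.

\begin{theorem}\label{thm:curves}
In a family over a curve, either $\chi$ is constant or only finitely many
members are of Hodge type.
\end{theorem}

\begin{proof}
By the cyclic vector lemma, the family is generically given by an equation
\eqref{eq:ode} with $a_j\in\bbC(X\times Z^\circ)$. We may replace $Z^\circ$
by a smooth finite cover; let $\bar Z$ be its smooth compactification. For
$z_0\in\bar Z\setminus Z^\circ$, let $v$ be the order of vanishing along
$X\times\{z_0\}$, and put
\[ a(z_0)=\max\big(0,\max_j-v(a_j)/j\big). \]
We choose the cover so that these numbers are integers. By the observation
above, $D=\sum a(z_0)z_0$ defines a completion. If $D=0$, then $\chi$ is a
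holomorphic map from a compact curve to an affine variety, so it is
constant. Otherwise $D$ is ample.
\end{proof}

Let $\scrL$ be a line bundle on $X$. A \emph{Fuchsian operator} of order $r$
is a logarithmic differential operator
$\scrL\to\scrL\otimes\Omega^{\otimes r}$ with principal symbol $1$. Its
\emph{Riemann scheme} is the list of its indicial polynomials at the points
of $S$.

\begin{theorem}\label{thm:fuchs}
Given $X$, $S$, $\scrL$ and $r$, only finitely many Fuchsian operators with
a given Riemann scheme are of Hodge type. In particular, only finitely many
are of geometric origin or have unitary monodromy.
\end{theorem}

\begin{proof}
Let $P_0$ be one such operator. The others differ from it by the logarithmic
operators $\scrL\to\scrL\otimes\Omega^{\otimes r}(-S)$ of order less than
$r$. Choose a basis $Q_1,\dots,Q_m$ of this space compatible with the order
filtration, and let $Q_\alpha$ have order $r-j(\alpha)$. For each $j$, the
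symbols $q_\alpha\in B_j$ of those $Q_\alpha$ with $j(\alpha)=j$ are
linearly independent. The jet bundles of the operators
\[ P_0+\sum_\alpha w_\alpha^{j(\alpha)}Q_\alpha,\qquad w\in\mathbb{A}^m, \]
form a family which includes every operator in question.

Write this operator in the form \eqref{eq:ode}. Then $a_j$ is a polynomial
in $w$ of degree at most $j$, whose part of degree $j$ is
$\sum_{j(\alpha)=j}w_\alpha^jq_\alpha/dx^j$. These parts all vanish only at
$w=0$. So $\mathbb{P}^m$ with its hyperplane at infinity is a completion,
and Theorem \ref{thm:ample} applies.
\end{proof}

\begin{corollary}\label{cor:sph}
On a compact Riemann surface, the conformal metrics of curvature $1$ with
given conical points and angles have only finitely many developing maps, up
to composition with M\"obius transformations.
\end{corollary}

\begin{proof}
A developing map is determined up to a M\"obius transformation by its
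Schwarzian equation. This is a Fuchsian operator of order two on a fixed
square root of the tangent bundle. Its Riemann scheme is determined by the
angles, and its monodromy lies in $SU(2)$.
\end{proof}

\begin{remark}
The exponents must be fixed: the connection $d-z\,dx/x$ has finite monodromy
for every rational $z$. For this family the conclusion of Lemma
\ref{lem:pcurv} fails.
\end{remark}

\section{Subvarieties of the de Rham Moduli Space}\label{sec:mm}

From now on $S=\emptyset$. For a flat bundle $V$ on $X$, consider the line
\[ \scrN(V)=\det R\Gamma(X,V)\otimes\det R\Gamma(X,V^\vee), \]
formed from coherent cohomology. If $V$ is semisimple, its automorphisms act
trivially on $\scrN(V)$, because all its flat summands have degree zero. By
Kempf's descent lemma \cite[2.3]{DN89}, these lines form an algebraic line
bundle $\scrN$ on $M_{dR}$. Our goal is the following theorem.

\begin{theorem}\label{thm:main}
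Let $Z\to M_{dR}$ be a finite morphism of varieties, and let
$\sigma\in H^0(Z,\scrN)$. Then a compact subset of $Z$ contains only
finitely many $z$ with $\chi(z)=\chi(z)^*$ and $\sigma(z)\ne0$. In
particular, $\sigma$ vanishes at all but finitely many points of Hodge type.
\end{theorem}

\begin{corollary}\label{cor:mm}
Let $Y$ be a smooth connected complex projective variety, and let $Z$ be a
closed irreducible subvariety of $M_{dR}(Y)$ of dimension $d>0$.
\begin{enumerate}
\item If $Z$ is affine, it contains only finitely many points of Hodge type.
\item If $Z$ has $d$ algebraically independent regular functions, then the
  points of Hodge type are not Zariski dense in $Z$.
\item If $d=1$, the number of points of Hodge type on $Z$ is bounded in
  terms of the degree of $Z$ in a fixed projective embedding of $M_{dR}(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a smooth curve $X\subseteq Y$ such that $\pi_1(X)\to\pi_1(Y)$ is
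surjective. Restriction is a closed immersion of Betti spaces, hence a
finite morphism of de Rham spaces, and it preserves Hodge type. For (i),
apply the theorem to finitely many sections which generate $\scrN$ on $Z$.

In (ii), the given functions define a map $Z\to\mathbb{A}^d$ which is finite
over a nonempty principal open set. So $Z$ has a regular function $u$ for
which $\{u\ne0\}$ is nonempty and affine. A nonzero section of $\scrN$ on
this set extends to $Z$ after multiplication by a power of $u$.

For (iii), note that every closed curve is affine, since $M_{dR}(Y)$ is
Stein. By (a), the points of Hodge type lie in a compact semianalytic set
$K$ on which $\chi=\chi^*$. By the theorem, each curve meets $K$ in a finite
set. Curves of bounded degree form a constructible family, so uniform
finiteness in the o-minimal structure $\mathbb{R}_{an}$ gives the bound.
\end{proof}

We fix $Z$ and $\sigma$ as in the theorem, define $W$ by \eqref{eq:W}, and
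let $V_z$ be the semisimple flat bundle attached to $z\in Z$.

\subsection{Quillen Metrics and Energy}

Fix a K\"ahler metric on $X$. A hermitian metric $h$ on $V$ gives a Quillen
norm on $\scrN(V)$, and we set $m(\sigma,h)=\pi\log\|\sigma\|_h$. In a flat
frame $h$ is a positive matrix, and the induced metric $h^*$ on $V^*$ has
matrix $h^{-1}$. For variables $\mu,\nu$ we write
\[ P_\mu=h^{-1}\partial_\mu h,\qquad F_{\mu\nu}=\partial_\nu P_\mu,
   \qquad\text{so that}\quad F_{\mu\nu}-F_{\nu\mu}=[P_\mu,P_\nu]. \]
The \emph{energy} of $h$ is $E(h)=\int\tr(P_xP_{\bar x})=E(h^*)$. Here and
below, integrals are taken over $X$ against the Lebesgue measure of the
local coordinate $x$.

Suppose that the monodromy of $V$ depends holomorphically on a parameter
$w$. Use flat frames holomorphic in $w$, and let $h$ depend smoothly on $w$.
The curvature theorem \cite{BGS88} says that the Quillen norm is smooth,
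with first Chern form the degree two part of
$\int_X\mathrm{ch}(V\oplus V^\vee)\mathrm{Td}(X)$. This part is
$2\int_X\mathrm{ch}_2(V,h)$. Thus, for a nonvanishing holomorphic section
$\sigma$,
\begin{equation}\label{eq:quillen}
\partial_w\partial_{\bar w}\,m(\sigma,h)
=\int\tr(F_{x\bar w}F_{w\bar x}-F_{w\bar w}F_{x\bar x}).
\end{equation}

\begin{lemma}\label{lem:G}
For $(z,z')\in W$, identify $V_{z'}$ with $V_z^*$, choose a metric $h$ on
$V_z$, and put
\[ G(z,z')=m(\sigma(z),h)+m(\sigma(z'),h^*)-E(h)\in[-\infty,\infty). \]
Then $G$ does not depend on $h$. It is subharmonic on every holomorphic disc
in $W$ over which the $V_z$ form a holomorphic family.
\end{lemma}

\begin{proof}
Let $h$ vary along a path with parameter $\tau$, constant for $\tau\le0$,
and put $s=h^{-1}\partial_\tau h$. Apply \eqref{eq:quillen} with
$\tau=w+\bar w$ and integrate by parts. We get
$\partial_\tau^2m=\partial_\tau\int\tr(P_x\partial_{\bar x}s)$. This gives
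the first of the formulas
\begin{equation}\label{eq:var}
\partial_\tau m(\sigma(z),h)=\int\tr(P_x\,\partial_{\bar x}s),\qquad
\partial_\tau m(\sigma(z'),h^*)=\int\tr(P_{\bar x}\,\partial_xs).
\end{equation}
The second follows on replacing $h$ by $h^{-1}$ and integrating by parts.
Both hold for arbitrary paths, since they involve only $h$ and $s$. Their
sum is $\partial_\tau E(h)$, which proves the first assertion.

Now let $w$ be a coordinate on a disc as in the statement. Passing from $h$
to $h^*$ replaces $F_{\mu\nu}$ by $-hF_{\nu\mu}h^{-1}$, and $V_z^*$ is
holomorphic in $\bar w$. So, away from the zeros of $\sigma$,
\[ \partial_w\partial_{\bar w}\,m(\sigma(z'),h^*)
   =\int\tr(F_{wx}F_{\bar x\bar w}-F_{w\bar w}F_{\bar xx}). \]
On the other hand
$\partial_w\tr(P_xP_{\bar x})=\tr(F_{wx}P_{\bar x}+P_xF_{w\bar x})$. Apply
$\partial_{\bar w}$, use the identities
$\partial_{\bar w}F_{wx}=\partial_xF_{w\bar w}$ and
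$\partial_{\bar w}F_{w\bar x}=\partial_{\bar x}F_{w\bar w}$, and integrate
by parts; note that $F_{w\bar w}$ is a global endomorphism. We find that
$\partial_w\partial_{\bar w}E$ is the sum of the last display and
\eqref{eq:quillen}. Hence $G$ is harmonic where it is finite, and tends to
$-\infty$ at the zeros of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $h_\tau$, $0\le\tau\le1$, be the pointwise geodesic between two metrics
on $V_z$. Put $E_\tau=E(h_\tau)$ and $\delta=\frac12(E_0+E_1)-E_{1/2}$. Then
$\delta\ge0$, and
\[ G(z,z')\le m(\sigma(z),h_0)+m(\sigma(z'),h_1^*)
   -E_{1/2}+2\sqrt{\delta E_{1/2}}. \]
\end{lemma}

\begin{proof}
The second expression in \eqref{eq:var} minus the first is
$\int\tr(s[P_x,P_{\bar x}])$. Therefore
\[ G=m(\sigma(z),h_0)+m(\sigma(z'),h_1^*)-E_{1/2}-\delta-J,\qquad
   J=\frac12\int_0^1\!\!\int\tr(s[P_x,P_{\bar x}])\,d\tau, \]
and it suffices to prove $|J|\le\delta+2\sqrt{\delta E_{1/2}}$.

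At a given point choose a flat frame in which $h_\tau=\diag(e^{\tau s_i})$,
and let $p=h_\tau^{-1/2}(\partial_xh_\tau)h_\tau^{-1/2}$. Then
\[ \tr(P_xP_{\bar x})=\sum|p_{ij}|^2,\qquad
   \tr(s[P_x,P_{\bar x}])=\sum(s_i-s_j)|p_{ij}|^2. \]
The Jacobi equation on the space of positive matrices reads
$\partial_\tau^2p_{ij}=\mu^2p_{ij}$, where $\mu=|s_i-s_j|/2$. If $\mu=0$,
the entry $p_{ij}$ contributes nothing to $J$ and a nonnegative amount to
$\delta$. Otherwise write
$p_{ij}=\alpha\cosh\mu(\tau-\frac12)+\beta\sinh\mu(\tau-\frac12)$. This
entry contributes $|\alpha|^2$ to $E_{1/2}$, and
$\delta_{ij}=(|\alpha|^2+|\beta|^2)\sinh^2(\mu/2)$ to $\delta$. Its
contribution to $J$ has absolute value
\[ \mu\int_0^1|p_{ij}|^2d\tau
   =\mu|\alpha|^2+(|\alpha|^2+|\beta|^2)\frac{\sinh\mu-\mu}2
   \le2|\alpha|\sqrt{\delta_{ij}}+\delta_{ij}, \]
because $\mu\le2\sinh(\mu/2)$ and $\sinh\mu-\mu\le\cosh\mu-1$. We conclude
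by summing, integrating, and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Decay at Infinity}

We use the following results of Simpson \cite[\S\S4, 11]{Sim97}. The moduli
space $M_{Hod}$ of semistable $t$-connections of rank $r$ and degree zero is
a good quotient of a scheme $\scrR$ of finite type which carries a universal
family. The part of $M_{Hod}$ where $t\ne0$ is $\mathbb{G}_m\times M_{dR}$.
After removing the nilpotent Higgs bundles from the fiber $t=0$, the
quotient by $\mathbb{G}_m$ exists and is proper.

\begin{proposition}\label{prop:decay}
The function $G$ is bounded above on compact subsets of $W$, and it tends to
$-\infty$ at infinity.
\end{proposition}

\begin{proof}
Let $(z_n,z_n')$ be a sequence in $W$; we may pass to subsequences. By
Simpson's results and (b), there are $t_n\in\bbC^*$ such that the
$t_n$-connections $(V_{z_n},t_n\nabla_n)$ are represented by points $y_n$
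which converge to a point $y$ on a resolution $\tilde\scrR$ of
$\scrR_{red}$. Either $\lim t_n\ne0$ and $z_n$ is bounded, or $\lim t_n=0$
and $y$ is a Higgs bundle which is not nilpotent. Define $t_n'$, $y_n'$ and
$y'$ in the same way for $z_n'$.

Choose smooth metrics on the universal bundle near $X\times\{y\}$ and near
$X\times\{y'\}$. They give metrics $h_{n,0}$ on $V_{z_n}$ and $h_{n,1}^*$ on
$V_{z_n'}=V_{z_n}^*$. Since $Z\to M_{dR}$ is finite, the coordinate of
$\sigma$ in an algebraic trivialization of $\scrN$ near $y$ is integral over
$\scrO_{\tilde\scrR,y}[1/t]$. The Quillen norm is continuous on
$\tilde\scrR$. Hence, with $R_n=\max(2,|t_n|^{-1},|t_n'|^{-1})$,
\begin{equation}\label{eq:log}
m(\sigma(z_n),h_{n,0})+m(\sigma(z_n'),h_{n,1}^*)\le C\log R_n.
\end{equation}
If $R_n$ is bounded, so are $E_0$ and $E_1$, and Lemma \ref{lem:convex}
bounds $G$ from above.

Assume now that $R_n\to\infty$. Then $-\nabla_n/R_n$ and $-\nabla_n'/R_n$
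converge to Higgs fields $\theta$ and $\theta'$ on the limit bundles, at
least one of which is not nilpotent. Their eigenvalues are bounded on $X$.
Apply Lemma \ref{lem:wkb} in rational frames of the universal bundle. It
shows that $(V_{z_n},h_{n,0})$ and $(V_{z_n},h_{n,1})$ are moderate, with
exponents the eigenvalues of $\theta$ and of $-\theta'$. By Proposition
\ref{prop:unique} these eigenvalues $\theta_i$ agree, and they are also the
exponents of adapted bases for the midpoints $h_{n,1/2}$. Let
\[ I=\int\sum_i|\theta_i/dx|^2>0. \]

We first bound $E_{1/2}$ from below. Give the positive matrices the
Riemannian metric $\tr((h^{-1}dh)^2)$. For $x=x_1+ix_2$, the energy density
is then $\frac14(|\partial_1h|^2+|\partial_2h|^2)$. On a disc with adapted
bases we have, uniformly,
\[ \dist\big(h_{n,1/2}(x),h_{n,1/2}(x')\big)
   =2R_n\Big(\sum_i(\phi_i(x)-\phi_i(x'))^2\Big)^{1/2}+o(R_n). \]
Cut horizontal and vertical segments into short pieces, and apply the
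Cauchy--Schwarz inequality on each piece. This shows that the energy on the
disc is at least $R_n^2$ times the integral of $\sum|\theta_i/dx|^2$ over
it, up to $o(R_n^2)$. Finitely many disjoint discs cover all of $X$ but a
set of arbitrarily small measure, so
\[ \lim E_{1/2}/R_n^2\ge I. \]

Next we bound $E_0$ and $E_1$ from above. The form $P_x\,dx$ is the
difference between the Chern connection and $\nabla_n$, and the Chern
connections converge. So $E_0/R_n^2$ tends to $\int|\theta/dx|_h^2$, where
$h$ is the metric chosen on the bundle at $y$. At each point of $X$, the
infimum of $|\theta|_h^2$ over all $h$ is $\sum|\theta_i|^2$, as one sees by
triangularizing. Moreover $|\theta|_h^2$ is convex along geodesics, being a
sum of exponentials. We may therefore patch nearly optimal local metrics
along geodesics, using cutoff functions. Since $\theta$ does not depend on
the metrics, we could have chosen them so that $\lim E_0/R_n^2\le1.1\,I$,
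and likewise $\lim E_1/R_n^2\le1.1\,I$.

With this choice $\lim\delta/E_{1/2}\le1/10$. Lemma \ref{lem:convex} and
\eqref{eq:log} now give
\[ \lim G(z_n,z_n')/R_n^2\le-(1-2/\sqrt{10})\,I<0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W_0$ be an irreducible component of $W$ on which $G$ is not identically
$-\infty$, and let $\tilde W\to W_0$ be a resolution. The variety $M_B$ has
a finite stratification by the dimensions and multiplicities of the
irreducible summands. On each stratum, the semisimple representations can
locally be chosen to vary holomorphically. The complement of a proper
analytic subset of $\tilde W$ maps into a single stratum, and there $G$ is
plurisubharmonic by Lemma \ref{lem:G}.

By Proposition \ref{prop:decay}, this function extends to a plurisubharmonic
function on $\tilde W$ which tends to $-\infty$ at infinity. The extension
attains a finite maximum, so it is constant, and $\tilde W$ is compact. As
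$Z\times Z^c$ is Stein, $W_0$ is a point.

Thus every $z$ with $\chi(z)=\chi(z)^*$ and $\sigma(z)\ne0$ gives an
irreducible component $\{(z,z)\}$ of $W$. A compact set meets only finitely
many components, which proves the first assertion. The second follows from
(a), since $Z\to M_B$ is proper.
\end{proof}

\begin{thebibliography}{KNPS15}

\bibitem[Bab23]{Bab23}
S.~Baba, \emph{Bers' simultaneous uniformization and the intersection of
Poincar\'e holonomy varieties}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[Beu02]{Beu02}
F.~Beukers, \emph{On Dwork's accessory parameter problem}, Math. Z.
\textbf{241} (2002).

\bibitem[BGS88]{BGS88}
J.-M.~Bismut, H.~Gillet, and C.~Soul\'e, \emph{Analytic torsion and
holomorphic determinant bundles I--III}, Comm. Math. Phys. \textbf{115}
(1988).

\bibitem[CM10]{CM10}
S.~Cappell and E.~Miller, \emph{Complex-valued analytic torsion for flat
bundles and for holomorphic bundles with $(1,1)$ connections}, Comm. Pure
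Appl. Math. \textbf{63} (2010).

\bibitem[Del87]{Del87}
P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Discrete
Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[DN89]{DN89}
J.-M.~Drezet and M.~S.~Narasimhan, \emph{Groupe de Picard des vari\'et\'es
de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent.
Math. \textbf{97} (1989).

\bibitem[EFW21]{EFW21}
D.~Eriksson, G.~Freixas i Montplet, and R.~Wentworth, \emph{Complex
Chern--Simons bundles in the relative setting}, arXiv preprint, 2021.

\bibitem[Ere20]{Ere20}
A.~Eremenko, \emph{Metrics of constant positive curvature with four conic
singularities on the sphere}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[Fal83]{Fal83}
G.~Faltings, \emph{Real projective structures on Riemann surfaces},
Compositio Math. \textbf{48} (1983).

\bibitem[Gro16]{Gro16}
M.~Groechenig, \emph{Moduli of flat connections in positive characteristic},
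Math. Res. Lett. \textbf{23} (2016).

\bibitem[Hin88]{Hin88}
M.~Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math.
\textbf{94} (1988).

\bibitem[JS21]{JS21}
G.~Jones and H.~Schmidt, \emph{A Manin--Mumford theorem for the maximal
compact subgroup of a universal vectorial extension of a product of elliptic
curves}, Int. Math. Res. Not. (2021).

\bibitem[Kat70]{Kat70}
N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications
of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem[KNPS15]{KNPS15}
L.~Katzarkov, A.~Noll, P.~Pandit, and C.~Simpson, \emph{Harmonic maps to
buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336}
(2015).

\bibitem[Lit21]{Lit21}
D.~Litt, \emph{Arithmetic representations of fundamental groups II:
finiteness}, Duke Math. J. \textbf{170} (2021); arXiv:1809.03524.

\bibitem[Nee85]{Nee85}
A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math.
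\textbf{122} (1985).

\bibitem[OV07]{OV07}
A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic
$p$}, Publ. Math. IH\'ES \textbf{106} (2007).

\bibitem[Ray83]{Ray83}
M.~Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points
de torsion}, Arithmetic and Geometry I, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem[Sch73]{Sch73}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the
period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Sch08]{Sch08}
D.~Schepler, \emph{Logarithmic nonabelian Hodge theory in characteristic
$p$}, arXiv preprint, February 2008.

\bibitem[Sim94]{Sim94}
C.~Simpson, \emph{Moduli of representations of the fundamental group of a
smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994).

\bibitem[Sim97]{Sim97}
C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Algebraic
Geometry (Santa Cruz 1995), Proc. Sympos. Pure Math. 62, Part 2, Amer. Math.
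Soc., 1997.

\end{thebibliography}
\end{document}
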